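\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ft}[1]{\widehat{#1}}

\begin{document}

\title{The sharp order in Moser's lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of magnitude in a lattice point problem of L.~Moser. Every planar convex body of area $A\ge1$ can be placed so as to cover at least $A+cA^{1/4}$ integer points, and also so as to cover at most $A-cA^{1/4}$. Conversely, for every $A\ge 1$ there is a convex body of area $A$ which covers $A+O(A^{1/4})$ integer points in every position. In dimension $d$ we show that the correct exponent is $(d-1)/(2d)$. We treat the problem as one of approximate tiling with many lattices at once.
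\end{abstract}

\maketitle
\tableofcontents

\section{Introduction to Moser's problem and its relation to tiling}

Take a convex body $K\subseteq\RR^d$ of volume $V$ and move it rigidly over the integer lattice. On average it covers $V$ lattice points. In 1959 L.~Moser \cite{LMoser} (see also \cite[Problem 12]{WMoser}) asked whether, in the plane, one can always beat this average by an amount which tends to infinity with the area, whatever the shape of $K$.

Let $L$ range over all congruent copies of $\ZZ^d$. The \emph{excess} and the \emph{deficit} of $K$ are
$$
E^+(K)=\max_L \#(K\cap L)-V,\qquad E^-(K)=V-\min_L\#(K\cap L),
$$
and the problem is to find the growth of
$$
f_d^\pm(V)=\inf\{E^\pm(K):\ K\subseteq\RR^d \text{ a convex body of volume } V\}.
$$
Note that the shape may depend on $V$, and that we are not allowed to dilate $K$.

This is a question about tiling. Zero excess would mean that $\one_K$ tiles, at level $V$, with every rotate of $\ZZ^d$, which is the property asked for in the Steinhaus tiling problem. So $f_d^\pm$ measures how close a convex body can come to being a common tile of all these lattices.

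Our starting point is the way Kolountzakis and Papageorgiou \cite[\S2]{KP}, following \cite{KW}, obtain lower bounds for common tiles. They project the tile onto a line which meets many of the dual lattices. The Fourier transform of the projection vanishes at all these points, which is more than a function with short support can do. We need a quantitative form of this. The transform of the projection is now only small at the dual points, and convexity takes the place of short support.

\subsection{Previous results}

Croft \cite{Croft} and Beck \cite{BeckS} showed that no bounded measurable set has the Steinhaus property. Moser's question was answered affirmatively by Beck \cite{Beck}, who proved that $f_2^\pm(A)\ge A^{1/9}$ for large $A$. We know of no later improvement. The expected exponent, a conjecture which we believe goes back to Beck, is $1/4$, as in the Gauss circle problem.

For an upper bound one can take a disk. Huxley's theorem \cite{Huxley} then gives the exponent $131/416=0.3149\ldots$, which has since been lowered only slightly. Disks cannot give $O(A^{1/4})$ for all $A$, by Hardy's $\Omega$-theorem \cite{Hardy}.

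Much more is known about the dilates $RK$ of a \emph{fixed} smooth body of positive curvature. The study of the discrepancy over random translations began with Kendall \cite{Kendall}; see \cite{Schlie} for a recent account. For balls, Parnovski and Sobolev \cite{PS} proved a lower bound of order $R^{(d-1)/2}$ when $d\not\equiv1\pmod 4$, and found that a small loss is unavoidable in their mean value bound in the other dimensions. Their device of comparing the frequencies $m$ and $2m$ reappears in our Lemma \ref{lm:key}. Other smooth bodies are treated in \cite{BCGT}. For planar convex bodies with no smoothness, lower bounds for the Fourier transform in terms of chords are proved in \cite{BT}, but after an average over dilations.

\subsection{Structure of this paper}

Our results are
\begin{equation}\label{main}
cA^{1/4}\le f_2^\pm(A)\le CA^{1/4}\quad(A\ge1),\qquad\quad f_d^\pm(V)=V^{\frac{d-1}{2d}+o(1)}\quad(d\ge2).
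\end{equation}

In \S\ref{sec:lower} we prove the lower bounds. The planar one is Theorem \ref{th:lower-plane}. It rests on an identity which expresses a combination of values of $\ft{\one_K}$ on one line as the integral of a nonnegative function. Theorem \ref{th:lower-d} deals with all dimensions.

In \S\ref{sec:upper} we construct bodies which match these bounds, by perturbing a ball at random. Theorem \ref{th:upper-d} gives the exponent in all dimensions, and Theorem \ref{th:upper-plane} gives the exact order in the plane.

We write $e(x)=e^{2\pi ix}$ and $\ft f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$. The distance from $x\in\RR$ to the nearest integer is $\|x\|$. In the planar theorems the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute. Elsewhere they may depend on $d$ and $\epsilon$. They may always depend on the order of a derivative or on a decay exponent $N$.

\section{How far a convex body is from being a common tile}\label{sec:lower}

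\subsection{Excess, deficit and the dual lattices}

Let $\mathcal R=\{|m|:m\in\ZZ^d\setminus\{0\}\}$. The duals of the rotates of $\ZZ^d$ meet each line through the origin at $0$ and at the points of $\pm\mathcal R$. Define
$$
M(K)=\sup\{|\ft{\one_K}(\xi)|:\ |\xi|\in\mathcal R\}.
$$
This is invariant under isometries, and $|M(K)-M(K')|\le|K\triangle K'|$. By the \emph{width} of $K$ we mean its least width.

\begin{lemma}\label{lm:basic}
Let $K$ be a convex body of volume $V$.
\begin{enumerate}
\item[(a)] $E^\pm(K)\ge M(K)$.
\item[(b)] $M(qK)\le q^dM(K)$ for every positive integer $q$.
\item[(c)] If the width of $K$ is at most $1/4$ then $M(K)\ge V/\sqrt2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a rotation $O$, the periodic function $N(x)=\sum_{m\in\ZZ^d}\one_K(O(m+x))$ has mean $V$ and Fourier coefficients $\ft{\one_K}(Om)$. The functions $V+E^+-N$ and $N-V+E^-$ are nonnegative, so their Fourier coefficients are bounded by their means $E^+$ and $E^-$. This proves (a). Part (b) holds because $q\mathcal R\subseteq\mathcal R$. For (c), place $K$ in the slab $|x_1|\le1/8$ and note that $\int_K\cos2\pi x_1\,dx\ge V/\sqrt2$.
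\end{proof}

\subsection{The lower bound in the plane}

\begin{theorem}\label{th:lower-plane}
If $K\subseteq\RR^2$ is a convex body with diameter $D$ and width $W\ge1/4$ then
\begin{equation}\label{DW}
M(K)\gtrsim D/\sqrt W.
\end{equation}
Consequently $E^\pm(K)\gtrsim A^{1/4}$ for every planar convex body of area $A\ge1$.
\end{theorem}

The second statement follows from the first and Lemma \ref{lm:basic}(a),(c), since $D/\sqrt W\ge\sqrt D\ge A^{1/4}$. In proving \eqref{DW} we may assume that $W$ exceeds a large absolute constant, by Lemma \ref{lm:basic}(b). By approximation we may also assume that $\partial K$ is smooth with positive curvature.

Let $v_\theta=(\cos\theta,\sin\theta)$ and $v_\theta^\perp=v_{\theta+\pi/2}$. Let $z(\theta)$ be the boundary point with outer normal $v_\theta$. Then $z'(\theta)=\rho(\theta)v_\theta^\perp$, where $\rho>0$ is the radius of curvature. For an interval $I$ we write $\rho(I)=\int_I\rho$, the length of the corresponding arc. The distances from $z(\beta)$ to the two supporting lines orthogonal to $v_\theta$ are
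$$
a(\theta,\beta)=(z(\theta)-z(\beta))\cdot v_\theta,\qquad b(\theta,\beta)=(z(\beta)-z(\theta+\pi))\cdot v_\theta .
$$

\begin{lemma}\label{lm:key}
For every $\theta$ and every $r>0$,
$$
\int_0^{2\pi}\frac{\sin^2(\pi r\,a(\theta,\beta))\,\sin^2(\pi r\,b(\theta,\beta))}{\sin^2(\beta-\theta)}\,d\beta\ \lesssim\ r^2\Big(|\ft{\one_K}(rv_\theta)|+|\ft{\one_K}(2rv_\theta)|\Big).
$$
\end{lemma}

\begin{proof}
Put $t(\beta)=z(\beta)\cdot v_\theta$, so that $t'(\beta)=-\rho(\beta)\sin(\beta-\theta)$, and let
$$
T(s)=\sin^2\big(\pi r(t(\theta)-s)\big)\,\sin^2\big(\pi r(s-t(\theta+\pi))\big).
$$
By the divergence theorem and an integration by parts,
\begin{align*}
\int_KT''(x\cdot v_\theta)\,dx&=\int_0^{2\pi} T'(t(\beta))\cos(\beta-\theta)\rho(\beta)\,d\beta\\
&=-\int_0^{2\pi}(T\circ t)'(\beta)\cot(\beta-\theta)\,d\beta=-\int_0^{2\pi}\frac{T(t(\beta))}{\sin^2(\beta-\theta)}\,d\beta.
\end{align*}
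There are no boundary terms, as $T\circ t$ vanishes to fourth order at $\theta$ and at $\theta+\pi$. The last integral is the one in the statement. Finally, $T''$ is a trigonometric polynomial with frequencies $\pm r,\pm2r$ and coefficients $O(r^2)$.
\end{proof}

If $r\in\mathcal R$ then $2r\in\mathcal R$. So for any intervals $B,\Theta$ of length $\delta$ which lie in a common interval of length $5\delta$, averaging Lemma \ref{lm:key} over $\theta\in\Theta$ gives
\begin{equation}\label{average}
M(K)\gtrsim\frac1{r^2\delta}\cdot\frac1{\delta^2}\int_B\int_\Theta\|ra\|^2\,\|rb\|^2\,d\theta\,d\beta\qquad(r\in\mathcal R).
\end{equation}
Our task is therefore to find short intervals on which $ra$ and $rb$ often stay away from the integers.

Call a $C^1$ function $f$ \emph{steep} on an interval $\Theta$ if $g\le|f'|\le4g$ on $\Theta$ for some monotone function $g\ge10^{-4}/|\Theta|$. If $f$ is steep then so is $rf$ for every $r\ge1$.

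\begin{lemma}\label{lm:steep}
If $f$ is steep on $\Theta$ and $0<\epsilon<1/2$ then $|\{\theta\in\Theta:\|f(\theta)\|\le\epsilon\}|\lesssim\epsilon|\Theta|$.
\end{lemma}

\begin{proof}
The function $G=1/(g\circ f^{-1})$ is monotone on $f(\Theta)$, with $\int G\le4|\Theta|$ and $\sup G\le10^4|\Theta|$. The measure in question is at most $\int G(s)\one_{\|s\|\le\epsilon}\,ds$. The integral of $\one_{\|s\|\le\epsilon}-2\epsilon$ over any interval has modulus at most $2\epsilon$. By the second mean value theorem our bound is at most $2\epsilon\int G+2\epsilon\sup G$.
\end{proof}

Differentiation gives
\begin{equation}\label{derivs}
\begin{gathered}
\partial_\theta a=\int_\beta^\theta\rho(\gamma)\cos(\theta-\gamma)\,d\gamma,\\
\partial_\theta b=(z(\beta)-z(\theta+\pi))\cdot v_\theta^\perp,\qquad
\partial_\theta^2b=\rho(\theta+\pi)-b.
\end{gathered}
\end{equation}
Also $a\le(z(\theta)-z(\beta))\cdot(v_\theta-v_\beta)\le D|\theta-\beta|$ and $a+b\ge W$, so
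\begin{equation}\label{b-large}
b\ge W-D|\theta-\beta|.
\end{equation}
Call an interval $I$ \emph{heavy} if $|I|\,\rho(I)\ge1/2000$. Taking $g=\frac12\rho([\beta,\theta])$ in \eqref{derivs} we see the following.

\smallskip
\noindent$(*)$ \emph{Let $B,I,\Theta$ be intervals of equal length which lie, in this order and without overlap, in an interval of length $1$. If $I$ is heavy then $a(\cdot,\beta)$ is steep on $\Theta$ for every $\beta\in B$.}
\smallskip

It remains to control $b$, and how we do this depends on the shape of $K$.

\begin{proof}[Proof of Theorem \ref{th:lower-plane}]
Throughout, $\epsilon$ is a sufficiently small absolute constant.

\medskip\noindent\textbf{Round bodies: $D\le10^4W$.}
Let $\delta=W^{-1/2}$. It is enough to show that $M(K)\gtrsim1/\delta$. The perimeter is at least $\pi W$, so some interval $I_0$ of length $\delta$ has $\rho(I_0)\ge W\delta/2$ and is heavy. Put $I_j=I_0+j\delta$.

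Suppose first that $\rho(I_j+\pi)\le W\delta/100$ for $j=1$ or for $j=3$. Take $B=I_{-1}$ and $\Theta=I_j$, and fix $\beta\in B$. By \eqref{b-large} we have $b\ge W/2$ on $\Theta$. By the formula for $\partial^2_\theta b$, the function $\partial_\theta b$ is within $W\delta/100$ of a function $h$ with $h'\le-W/2$. Now $h$ drops by at least $W\delta/6$ across the middle third of $\Theta$. Hence on the first or on the last third it has constant sign and $|h|\ge W\delta/12$. On that third $b$ is steep, with $g=|h|/2$. By $(*)$ and Lemma \ref{lm:steep}, both $\|a\|$ and $\|b\|$ exceed $\epsilon$ on at least a sixth of $\Theta$. So \eqref{average} with $r=1$ gives $M(K)\gtrsim1/\delta$.

Otherwise $I_1+\pi$ and $I_3+\pi$ are both heavy. Let $\beta\in I_0+\pi$, $\beta'\in I_2+\pi$ and $\Theta=I_4+\pi$. The three functions
$$
a(\theta,\beta),\qquad a(\theta,\beta'),\qquad a(\theta,\beta)-a(\theta,\beta')=b(\theta,\beta')-b(\theta,\beta)
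$$
are steep on $\Theta$: the first two by $(*)$, and the third by \eqref{derivs} with $g=\frac12\rho([\beta,\beta'])$. So for at least half of the $\theta\in\Theta$ all three are at distance more than $\epsilon$ from $\ZZ$. For such $\theta$ we have $\|a\|\,\|b\|\ge\epsilon^2/2$ at $(\theta,\beta)$ or at $(\theta,\beta')$. Adding \eqref{average} for $B=I_0+\pi$ and for $B=I_2+\pi$, with $r=1$, we again get $M(K)\gtrsim1/\delta$.

\medskip\noindent\textbf{Long bodies: $D>10^4W$.}
Place $K$ in a vertical strip of width $W$ so that its projection on the vertical axis is $[0,H]$. Then $0.99D\le H\le D$. Let $X(\theta)$ and $Y(\theta)$ be the heights of $z(\theta)$ and $z(\theta+\pi)$. On $[-\pi/2,\pi/2]$ the function $X$ increases from $0$ to $H$, with $X'=\rho\cos\theta$, while $Y$ decreases. Put
$$
\alpha=100W/D\le 1/100,\qquad\delta=\sqrt W/D.
$$
We must show that $M(K)\gtrsim1/\delta$. Since $\int_{-\pi/2}^{\pi/2}\rho|\sin\theta|\,d\theta\le2W$, the variation of $X$ outside $[-\alpha,\alpha]$ is at most $2W\cot\alpha\le D/50$. Thus
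\begin{equation}\label{ends}
X(-\alpha)\le D/50,\qquad X(\alpha)\ge H-D/50.
\end{equation}

\emph{Case 1: every subinterval $I$ of $[-\alpha,\alpha]$ with $|I|\le\delta$ has $\rho(I)<D/100$.}
Let $\theta_0<\theta_1<\theta_2$ be the points of $(-\alpha,\alpha)$ where $X$ equals $0.5H$, $0.6H$ and $0.7H$. After a reflection in a horizontal line we may assume that $Y(\theta_0)\le H/2$. Our hypothesis gives $\theta_2-\theta_1>\delta$, and \eqref{ends} gives $\rho([\theta_2,\alpha])\ge D/4$. So some interval $I$ of length $\delta$, with left endpoint in $[\theta_2,\alpha]$, has
$$
\rho(I)\ge\frac D4\cdot\frac{\delta}{3\alpha}=\frac1{1200\,\delta}
$$
and is heavy. Take $B=I-\delta$ and $\Theta=I+\delta$, both contained in $[\theta_1,2\alpha]$. For $\beta\in B$ the function $X(\beta)-Y(\theta)$ is increasing on $\Theta$ and is at least $H/10$. By \eqref{derivs}, $\partial_\theta b$ differs from $(X(\beta)-Y(\theta))\cos\theta$ by at most $W$. Hence $b$ is steep on $\Theta$, with $g=\frac12(X(\beta)-Y(\theta))$. So is $a$, by $(*)$. Lemma \ref{lm:steep} and \eqref{average} with $r=1$ give $M(K)\gtrsim1/\delta$.

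\emph{Case 2: some subinterval $I$ of $[-\alpha,\alpha]$ with $|I|\le\delta$ has $\rho(I)\ge D/100$.}
Now $K$ has a long, nearly flat side, and $b$ may well be nearly a constant integer, as it is for a rectangle. Here we bring in more of the dual lattices. (Diophantine properties of square roots also play a role in \cite{Beck}.)

Let $\delta_1=W^{1/4}/D$. Subdividing $I$, we find an interval $I'$ of length $\delta_1$ with $\rho(I')\ge D\delta_1/(200\delta)=1/(200\delta_1)$, so $I'$ is heavy. Take $B=I'-\delta_1$ and $\Theta=I'+\delta_1$, both in $[-2\alpha,2\alpha]$. On $\Theta\times B$ we have
$$
W/2\le b\le W+2\alpha D=201W.
$$
For a large integer $q$ consider $r_j=\sqrt{q^2+j^2}\in\mathcal R$, $0\le j\le10$. The tenth derivative of $\sqrt{1+x^2}$ does not vanish at $0$, so the tenth difference $\Delta=\sum_j(-1)^j\binom{10}jr_j$ satisfies $|\Delta|\asymp q^{-9}$. Choose $q\asymp W^{1/9}$ such that $201W|\Delta|\le1/2$. Then, at every point of $\Theta\times B$,
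$$
2^{10}\max_j\|r_jb\|\ge\|b\Delta\|=|b\Delta|\gtrsim1.
$$
By $(*)$ and Lemma \ref{lm:steep}, all eleven numbers $\|r_ja\|$ exceed $\epsilon$ on at least half of $\Theta\times B$. Summing \eqref{average} over $r=r_0,\ldots,r_{10}$ we obtain
$$
M(K)\gtrsim q^{-2}\delta_1^{-1}\asymp DW^{-17/36}\ge DW^{-1/2}.\qedhere
$$
\end{proof}

\begin{question}
Does the excess tend to infinity with the area, uniformly, if convex bodies are replaced by arbitrary bounded measurable sets?
\end{question}

\subsection{The lower bound in all dimensions}

We have no analogue of Lemma \ref{lm:key} when $d\ge3$. But if a loss of $V^\epsilon$ is allowed, the radii $\sqrt{n^2+j^2}$ can do all the work. We send a narrow beam of waves with these frequencies through $K$. They are in phase where the beam enters, and they cancel where it leaves.

We use the following case of van der Corput's test \cite[Theorem 5.13]{Tit}: if $k\ge4$ and $F$ is real and smooth with $|F^{(k)}|\asymp1/J$ on $[0,J]$, then
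\begin{equation}\label{vdc}
\Big|\frac1J\sum_{j=1}^Je(F(j))\Big|\lesssim J^{-1/(2^k-2)}.
\end{equation}

\begin{theorem}\label{th:lower-d}
Let $d\ge2$ and $\epsilon>0$. Every convex body $K\subseteq\RR^d$ of volume $V\ge1$ satisfies
$$
E^\pm(K)\ge M(K)\gtrsim V^{\frac{d-1}{2d}-\epsilon}.
$$
\end{theorem}

\begin{proof}
By John's theorem we may assume that $\mathcal E\subseteq K\subseteq d\mathcal E$ for an ellipsoid $\mathcal E$ centered at $0$. Let $w\lesssim V^{1/d}$ be its smallest semi-axis. By Lemma \ref{lm:basic}(b),(c) we may assume that $w$ is large in terms of $d$ and $\epsilon$. Below, $o(1)$ refers to $w\to\infty$.

\emph{The point of entry.} Slide $\frac12\mathcal E$ along its shortest axis until it first touches $\partial K$. It moves by at most $dw$. Let $\nu$ be an outer unit normal of $K$ at a point of contact, and let $h$ be the support function of $\frac12\mathcal E$ at $\nu$. The support function of $K$ at $\nu$ is at least $2h$ and at most $dw+h$. Hence $w/2\le h\le dw$.

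Use orthonormal coordinates $(s,t)\in\RR^{d-1}\times\RR$, with the origin at the point of contact and the $t$-axis along $-\nu$. Then
$$
K=\{(s,t):s\in\Omega,\ \phi(s)\le t\le\psi(s)\},\qquad0\le\phi\le\psi\le4d^2w.
$$
Let $|\cdot|_*$ be the norm with unit ball $\frac12\mathcal E$, so that $|x|_*\le2|x|/w$. Write $|(s,0)|_*=|Ps|$ with $P$ positive definite. The operator norm of $P$ is at most $2/w$, and $\det P\asymp h/V\asymp w/V$. The displaced ellipsoid is $\{|(s,t)|_*^2\le2t/h\}$, and $|(s,t)|_*^2\le2|Ps|^2+8t^2/w^2$. Therefore
\begin{equation}\label{graphs}
|Ps|\le\frac1{4d}\quad\Longrightarrow\quad s\in\Omega,\quad\phi(s)\le2dw|Ps|^2,\quad\psi(s)\ge\frac w{8d}.
\end{equation}

\emph{The beam.} Fix an even $k\ge4$ with $1/(k-1)\le\epsilon$, and a large integer $J$ to be chosen in terms of $d$ and $k$. Put
$$
n=\lceil(Jw)^{1/(k-1)}\rceil,\qquad r_j=\sqrt{n^2+j^2}\in[n,n+1]\quad(1\le j\le J),\qquad B=\sqrt{nw}\,P.
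$$
Fix a Schwartz function $g\ge0$ on $\RR^{d-1}$, with $\ft g$ compactly supported, such that $\int g=1$ and $\int g(y)\min(2,8\pi d|y|^2)\,dy\le1/2$. For $r\in\{r_1,\ldots,r_J\}$ let
$$
u_r(s,t)=\int\ft g(\eta)\,e\Big(B\eta\cdot s+t\sqrt{r^2-|B\eta|^2}\Big)\,d\eta.
$$
All the frequencies of $u_r$ have length $r\in\mathcal R$, so
\begin{equation}\label{flux}
\Big|\int_\Omega\big(u_r(s,\psi(s))-u_r(s,\phi(s))\big)\,ds\Big|=\Big|\int_K\partial_tu_r\Big|\lesssim nM(K).
\end{equation}
We have $u_r(s,t)=e(rt)H_r(Bs,t)$, where
$$
H_r(y,t)=\int\ft g(\eta)e(\eta\cdot y+t\omega_r(\eta))\,d\eta,\qquad\omega_r(\eta)=\sqrt{r^2-|B\eta|^2}-r.
$$
The norm of $B$ is at most $2\sqrt{n/w}$. So on the support of $\ft g$ we have $\omega_r=O(1/w)$ and $\omega_r-\omega_n=O(1/(nw))$, together with all derivatives in $\eta$. Integrating by parts, we get for $0\le t\le4d^2w$
\begin{equation}\label{beam}
|H_n|\lesssim\kappa(y),\qquad|H_r-H_n|\lesssim\frac{\kappa(y)}n,\qquad|H_n-g|\lesssim\frac tw\,\kappa(y),
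\end{equation}
where $\kappa(y)=(1+|y|)^{-d-2}$ and the constants depend only on $d$.

Substitute $y=Bs$ in \eqref{flux}. By \eqref{beam} the range $|y|>\sqrt{nw}/(4d)$ contributes $o(1)/\det B$. In the remaining range \eqref{graphs} applies. There $\phi\le2d|y|^2/n$, so $|e(r\phi)-1|\le\min(2,8\pi d|y|^2)$. With \eqref{beam} this gives
$$
\operatorname{Re}\int_\Omega u_r(s,\phi(s))\,ds\ge\frac{1/2-o(1)}{\det B}.
$$
In the same range $t=\psi(s)$ lies in $[w/(8d),4d^2w]$. For such $t$ the $k$-th derivative of $x\mapsto t\sqrt{n^2+x^2}$ has size $\asymp wn^{1-k}\asymp1/J$ on $[0,J]$, with constants depending only on $d$ and $k$, because $k$ is even. By \eqref{vdc} and \eqref{beam} we can fix $J$ so large that
$$
\Big|\frac1J\sum_{j=1}^J\int_\Omega u_{r_j}(s,\psi(s))\,ds\Big|\le\frac{1/4+o(1)}{\det B}.
$$
Averaging \eqref{flux} over $j$ we conclude that
$$
M(K)\gtrsim\frac1{n\det B}\asymp V(nw)^{-(d+1)/2}.
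$$
Since $nw\lesssim w^{1+\epsilon}\lesssim V^{(1+\epsilon)/d}$, the theorem follows.
\end{proof}

\section{Convex bodies which almost tile with every rotated lattice}\label{sec:upper}

We need three standard facts; see \cite{BLM} for the first two and \cite{AS} for the third.
\begin{itemize}
\item \emph{Bounded differences.} If $\Delta$ is a function of independent random variables, and changing the $i$-th changes $\Delta$ by at most $c_i$, then $\PP(|\Delta-\EE\Delta|>\tau)\le2\exp(-2\tau^2/\sum c_i^2)$.
\item \emph{Bernstein's inequality.} If the $X_i$ are independent, real and of mean zero, with $|X_i|\le b$ and $\sum\EE X_i^2\le v$, then $\PP(|\sum X_i|>\tau)\le2\exp(-\tau^2/(2v+b\tau))$.
\item \emph{The local lemma.} Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $m$ of the others. If $3p(m+1)\le1$ then with positive probability none of them occurs.
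\end{itemize}
In both theorems of this section a ball will do when the volume is bounded, so we assume it is large.

\subsection{Random bodies in all dimensions}

\begin{theorem}\label{th:upper-d}
Let $d\ge2$ and $\epsilon>0$. For every $V\ge1$ there is a convex body $K\subseteq\RR^d$ of volume $V$ with $E^\pm(K)\lesssim V^{\frac{d-1}{2d}+\epsilon}$.
\end{theorem}

\begin{proof}
Let $R$ be the radius of a ball of volume $V$ and let $Q=\{|x|\le2R\}$. Fix a large integer $J=J(d,\epsilon)$ and a real $\chi\in C_c^\infty(\RR^d)$ with $\sum_{i\in\ZZ^d}\chi(x-i)^2=1$. For $0\le j\le J$ put
$$
\lambda_j=R^{\frac23(1-j/J)},\qquad a_j=\frac{\lambda_j^2}{R\log^2R},
$$
and for $-1\le j\le J$ put
$$
F_j(x)=\frac{|x|^2}{2R}+\sum_{l=0}^ja_l\sum_ig_{l,i}\,\chi(x/\lambda_l-i).
$$
Here the $g_{l,i}$ are independent standard Gaussians, and we keep only the $O(R^d)$ terms whose support meets $Q$. Let $K_t=\{x\in Q:F_J(x)\le t\}$ for $R/4\le t\le R$.

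Call a coefficient \emph{tame} if $|g_{l,i}|\le\log R$. All of them are tame outside an event of probability $\exp(-c\log^2R)$. For tame coefficients
\begin{equation}\label{tame}
\Big|\partial^\gamma\Big(F_j-\frac{|x|^2}{2R}\Big)\Big|\lesssim\sum_{l\le j}\frac{\lambda_l^{2-|\gamma|}}{R\log R}.
\end{equation}
In particular the eigenvalues of the Hessian of $F_j$ lie between $1/(2R)$ and $2/R$, and $K_t$ is convex.

Fix $t$ and a congruent copy $L=O(\ZZ^d+x_0)$ of $\ZZ^d$. Let $p_j(x)$ be the probability that $x\in K_t$, given the coefficients of the levels $l\le j$. Then $p_J=\one_{K_t}$, and for $j<J$
$$
p_j=\one_Q\,\Psi\Big(\frac{t-F_j}{s_j}\Big),\qquad s_j^2=\sum_{l>j}a_l^2,
$$
where $\Psi$ is the normal distribution function. The quantities
$$
\Delta_j=\sum_{x\in L}p_j(x)-\int p_j
$$
form a martingale bounded by $O(R^d)$. Removing the factor $\one_Q$ from $p_{-1}$ changes $\Delta_{-1}$ by $O(1)$. As $s_{-1}\ge R^{1/4}$, the derivatives of order $N$ of the resulting function have $L^1$ norm $O(R^{d-N/4})$. So $\Delta_{-1}=O(1)$ by Poisson summation.

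Now fix $0\le j\le J$ and tame coefficients at the levels below $j$. Let $c_i$ be the largest change in $\Delta_j$ caused by changing $g_{j,i}$, all coefficients of level $j$ being tame. With $P=R^{2/J}$, we claim that
\begin{equation}\label{ci}
\sum_ic_i^2\lesssim P^{2d+2}R^{d-1}.
\end{equation}

Write $\lambda=\lambda_j$ and $k=R/\lambda^2$, so that $1/k\le\lambda$. Call $i$ \emph{active} if $|F_{j-1}-t|\le1/k$ somewhere on the support $Q_i$ of $\chi(\cdot/\lambda-i)$. If $i$ is not active then, on $Q_i$, the function $F_j-t$ has the sign of $F_{j-1}-t$ and modulus at least $1/(2k)$. In that case $c_i=0$ when $j=J$. When $j<J$ we get $c_i\le R^{-d}$ from the decay of $\Psi'$, because
$$
\mu:=\frac1{ks_j}\asymp R^{4/(3J)}\log^2R.
$$

For active $i$ choose a point $x_i$ of the convex surface $\Sigma=\{F_{j-1}=t\}$ within $O(\lambda)$ of $Q_i$, and let $\nu_i$ be the outer unit normal there. A ball of radius $\varrho\gtrsim\lambda$ contains $x_i$ for $O((\varrho/\lambda)^{d-1})$ values of $i$. When $j=J$ we have $\lambda=1$, so there are $O(R^{d-1})$ active indices, each with $c_i=O(1)$, and \eqref{ci} holds.

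Let $j<J$ and let $i$ be active. Consider
$$
G_i=\frac{\partial p_j}{\partial g_{j,i}}=-\frac{a_j}{s_j}\,\chi(x/\lambda-i)\,\Psi'\Big(\frac{t-F_j}{s_j}\Big)
$$
in the coordinates $x=x_i+\lambda y'+k^{-1}y_d\nu_i$, where $y'\perp\nu_i$. By \eqref{tame} and Taylor's formula, $k(F_j-t)-|\nabla F_{j-1}(x_i)|\,y_d$ is bounded on $Q_i$ together with all its $y$-derivatives. Also $|\nabla F_{j-1}|\asymp1$ on $\Sigma$. Hence $G_i$ is supported in $|y'|\lesssim1$ and $|\partial_y^\gamma G_i|\lesssim\mu^{1+|\gamma|}e^{-cy_d^2}$. Writing $\xi'$ for the component of $\xi$ orthogonal to $\nu_i$, we obtain
$$
|\ft{G_i}(\xi)|\lesssim\frac{\mu\lambda^{d-1}}k\Big(1+\frac{\lambda|\xi'|+|\xi\cdot\nu_i|/k}\mu\Big)^{-N}.
$$
Let $N_i$ be the number of nonzero points of $O\ZZ^d$ in the tube
$$
T_i=\{|\xi'|\le P/\lambda,\ |\xi\cdot\nu_i|\le Pk\}\subseteq\{|\xi|\le2Pk\}.
$$
Since $P/\mu\ge R^{1/(2J)}$, Poisson summation with $N$ large gives
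$$
c_i\lesssim P\lambda^{d-1}k^{-1}N_i+R^{-d}.
$$

If $2Pk<1$ then all the $N_i$ vanish. Otherwise $N_i\lesssim P^dk$, as $\lambda\ge1$. To bound $\sum N_i$, observe that the lower bound on the Hessian gives $\nu_i\cdot(x_i-x_{i'})\gtrsim|x_i-x_{i'}|^2/R$. Adding the same inequality with $i$ and $i'$ exchanged, we get $|x_i-x_{i'}|\lesssim R|\nu_i-\nu_{i'}|$. Now $\xi\in T_i$ forces $\nu_i$ to be within $O(P/(\lambda|\xi|))$ of $\pm\xi/|\xi|$. This confines $x_i$ to two balls of radius $O(\lambda Pk/|\xi|)$. Therefore
$$
\sum_iN_i\lesssim\sum_{\xi\in O\ZZ^d,\ 0<|\xi|\le2Pk}\Big(\frac{Pk}{|\xi|}\Big)^{d-1}\lesssim(Pk)^d.
$$
It follows that $\sum c_i^2\lesssim P^{2d+2}(\lambda^2k)^{d-1}$, which is \eqref{ci}.

Truncating the coefficients of level $j$ to $[-\log R,\log R]$ changes the conditional mean of $\Delta_j$ by $O(1)$. We apply the bounded differences inequality to the truncated variables and sum over $j$. Outside an event of probability $\exp(-c\log^2R)$ we get
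\begin{equation}\label{disc-d}
\big|\#(K_t\cap L)-|K_t|\big|=|\Delta_J|\lesssim P^{d+1}R^{(d-1)/2}\log R.
\end{equation}
So there are tame coefficients for which \eqref{disc-d} holds for all $(t,O,x_0)$ in an $R^{-d-1}$-net of $[R/4,R]\times SO(d)\times[0,1]^d$.

By continuity some $t=R/2+O(R^{1/3})$ has $|K_t|=V$. The function $F_J$ is $O(1)$-Lipschitz on $Q$. So for any $L$ the number $\#(K_t\cap L)$ lies between $\#(K_{t'}\cap L')$ and $\#(K_{t''}\cap L')$, for parameters from the net with $t',t''=t+O(R^{-d})$. These two bodies have volume $V+O(1)$. Hence \eqref{disc-d} holds for $K_t$ and every $L$, and the theorem follows if $J$ is large enough.
\end{proof}

\begin{remark}
For suitable large $R$ a sphere of radius $R$ carries $\gtrsim R^{d-2}$ lattice points, and a small translation of the ball loses at least half of them. So when $d\ge4$ these bodies beat such balls by a power of the volume.
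\end{remark}

\subsection{The exact order in the plane}

A union bound over all rotations costs at least a power of $\log R$. To avoid it we use the fact that, for a given rotation, the low frequencies see only a few short arcs of the boundary. We fix the body in stages and apply the local lemma at each stage, in the manner of Leighton, Maggs and Rao \cite{LMR}.

\begin{theorem}\label{th:upper-plane}
For every $A\ge1$ there is a smooth convex body $K\subseteq\RR^2$ of area $A$ with $E^\pm(K)\lesssim A^{1/4}$.
\end{theorem}

Let $\pi R^2=A$ and $n=\lceil\sqrt R\rceil$. Fix a smooth $\chi\ge0$, supported in $(-1,1)$, with $\sum_{i\in\ZZ}\chi(s-i)=1$. For $y\in\RR^{\ZZ/n\ZZ}$ define the $2\pi$-periodic function
$$
u_y(\alpha)=\sum_{i\in\ZZ}y_i\,\chi\Big(\frac{n\alpha}{2\pi}-i\Big).
$$
We only use vectors with $\max|y_i|\le\eta$, for a small absolute constant $\eta$. Then $|u_y^{(l)}|\le R^{l/2}/10$ for $l=0,1,2$, and $|u_y^{(l)}|\lesssim R^{l/2}$ for all $l$. For $|t|\le1$ let $K_{y,t}$ be the region bounded by the polar curve
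$$
r(\alpha)=R+t+u_y(\alpha).
$$
It is convex, since $r^2+2r'^2-rr''>0$, and its area equals $A$ for some $|t|\le1/2$.

Fix a smooth even $\omega$ with $\one_{[-1,1]}\le\omega\le\one_{[-2,2]}$, and a smooth radial $\psi\ge0$ of integral $1$ supported in the unit disk. For $m\in\ZZ^2\setminus\{0\}$ put
\begin{gather*}
Z_m=\frac1{|m|}\int\omega(\sigma)\,e\Big(|m|\Big(\frac{\sigma^2}2-u_y\Big(\theta+\arg m+\frac\sigma{\sqrt R}\Big)\Big)\Big)\,d\sigma,\\
c_m=\ft\psi(m/\sqrt R)\,e\big(m\cdot x-|m|(R+t)\big),\qquad S(y;\theta,x,t)=\sum_{m\ne0}c_mZ_m.
\end{gather*}
Theorem \ref{th:upper-plane} follows from the next two lemmas. Suprema are over $\theta\in\RR$, $x\in[0,1]^2$ and $|t|\le1$.

\begin{lemma}\label{lm:reduce}
If $|t_0|\le1/2$ then $E^\pm(K_{y,t_0})\lesssim\sqrt R\,(1+\sup|S(y;\cdot)|)$.
\end{lemma}

\begin{proof}
Let $\psi_R(x)=R\psi(\sqrt Rx)$. The indicator of $K_{y,t_0}$ lies between the two functions $\one_K*\psi_R$ with $K=K_{y,t}$, $t=t_0\pm2/\sqrt R$. The three areas differ by $O(\sqrt R)$. Let $O_\theta$ be the rotation by $\theta$. By Poisson summation over $O_\theta(\ZZ^2+x)$ it is enough to bound
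\begin{equation}\label{poisson}
\sum_{m\ne0}\ft\psi(m/\sqrt R)\,\ft{\one_K}(O_\theta m)\,e(m\cdot x).
\end{equation}

Let $\xi=\ell v_\varphi$ with $\ell\ge1$. The divergence theorem and the substitution $\alpha=\varphi+\sigma/\sqrt R$ give
$$
\ft{\one_K}(\xi)=\frac{i\sqrt R}{2\pi\ell}\int_{\RR/2\pi\sqrt R\ZZ}e(-\ell\Phi(\sigma))\,p(\sigma)\,d\sigma,
$$
where $\Phi=r\cos(\alpha-\varphi)$ and $p=R^{-1}\partial_\alpha(r\sin(\alpha-\varphi))$. As functions of $\sigma$, both $p$ and $\Phi''$ are bounded together with all their derivatives. If the distance $d(\sigma)$ from $\sigma$ to $\pi\sqrt R\,\ZZ$ is at least $1$, then $|\Phi'(\sigma)|\ge d(\sigma)/2$.

Use $\omega$ to cut out two windows, around $0$ and around $\pi\sqrt R$. Two integrations by parts show that the rest contributes $O(\sqrt R\,\ell^{-3})$ to $\ft{\one_K}(\xi)$. In the first window
$$
p=1+O(1/R),\qquad\Phi=R+t+u_y(\alpha)-\sigma^2/2+O(1/R).
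$$
So for $\xi=O_\theta m$ this window contributes
$$
\frac{i\sqrt R}{2\pi}\,e(-|m|(R+t))\,Z_m+O(R^{-1/2}).
$$
The contribution of the second window is the complex conjugate of that of the first window for $-\xi$. Since $\sum|\ft\psi(m/\sqrt R)|\lesssim R$ and $\sum|m|^{-3}<\infty$, all the errors add up to $O(\sqrt R)$ in \eqref{poisson}.
\end{proof}

\begin{lemma}\label{lm:choose}
There is a $y$ with $\max|y_i|\le\eta$ and $\sup|S(y;\cdot)|\lesssim1$.
\end{lemma}

\begin{proof}
Let $Y_0,Y_1,\ldots$ be random vectors in $\RR^{\ZZ/n\ZZ}$ all of whose coordinates are independent, with a fixed smooth density supported in $[-1,1]$. For $k>0$ and real $\ell,\ell',\alpha,\alpha'$ we have
\begin{equation}\label{decay}
\Big|\EE\,e\Big(\frac{\ell\,u_{Y_j}(\alpha)-\ell'u_{Y_j}(\alpha')}k\Big)\Big|\lesssim\Big(1+\frac{|\ell-\ell'|}k\Big)^{-N}.
\end{equation}
Indeed, the argument of $e(\cdot)$ is a linear form in at most four coordinates, and its coefficients add up to $(\ell-\ell')/k$.

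Let $k_0$ be a large absolute constant. The implied constants below do not depend on it. Put $k_{j+1}=k_j^2$, let $J$ be the last index with $k_J\le R^{1/10}$, and take
$$
y=\sum_{j=0}^JY_j/k_j.
$$
Then $\max|y_i|\le2/k_0\le\eta$. Let $\EE_j$ denote integration over $Y_{j+1},\ldots,Y_J$, so that $\EE_JS=S$. By \eqref{decay} with $\ell'=0$,
$$
|\EE_{-1}S|\lesssim\sum_{m\ne0}|m|^{-1}(1+|m|/k_0)^{-2}\lesssim k_0.
$$
So it suffices to show that, for $0\le j\le J$ and any values of $Y_0,\ldots,Y_{j-1}$, there is a value of $Y_j$ with
\begin{equation}\label{stage}
\sup|\EE_jS-\EE_{j-1}S|\le3k_j^{-1/4}.
\end{equation}
From now on $k=k_j$ and only $Y_j$ is random.

\medskip\noindent\emph{Single terms.}
The variables $W_m=\EE_jZ_m-\EE_{j-1}Z_m$ have mean zero, and
\begin{equation}\label{W}
|W_m|\lesssim\min\Big(|m|^{-3/2},\frac1k\Big),\qquad
|\EE\,W_m\overline{W_{m'}}|\lesssim\Big(1+\frac{\big||m|-|m'|\big|}k\Big)^{-N}.
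\end{equation}
The bound $|m|^{-3/2}$ is the second derivative test for the oscillatory integral $Z_m$, whose phase has second derivative at least $0.9|m|$. For the other two bounds write
$$
\EE_jZ_m=\int h_m(\sigma)\,e\Big(-\frac{|m|}k\,u_{Y_j}\Big(\theta+\arg m+\frac\sigma{\sqrt R}\Big)\Big)\,d\sigma,
$$
where $h_m$ does not depend on $Y_j$ and $|h_m|\le\omega/|m|$. The exponential is $1+O(|m|/k)$, which gives the bound $1/k$, and \eqref{decay} gives the bound on the covariance.

\medskip\noindent\emph{Truncation.}
Let $\Lambda=\min(k^{12},R^{3/5})$. We claim that the terms with $|m|>\Lambda$ contribute $O(1/k)$ to $\sum c_mW_m$. For $|m|>R^{3/5}$ this follows from the decay of $\ft\psi$. That settles the case $j=J$, since $k_J>R^{1/20}$. If $j<J$ then \eqref{decay}, applied to $Y_{j+1}$, gives $|W_m|\lesssim k^4|m|^{-3}$, and the sum of this over $|m|>k^{12}$ is $O(k^{-8})$. So we may work with
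$$
S'=\sum_{0<|m|\le\Lambda}c_mW_m.
$$

\medskip\noindent\emph{One position.}
Fix $\theta,x,t$ and let $\Gamma_i=[2\pi i/n,2\pi(i+1)/n)$. Write $S'=\sum_iX_i$, where $X_i$ collects the $m$ in the sector $\theta+\arg m\in\Gamma_i$. The variable $X_i$ depends only on the coordinates $i-1,\ldots,i+2$ of $Y_j$. So the $X_i$ can be split into at most seven families of independent variables. A sector contains $O(1+\ell/\sqrt R)$ lattice points with $\ell\le|m|<\ell+1$, whence
\begin{equation}\label{Xsup}
|X_i|\lesssim\sum_{1\le\ell\le\Lambda}\Big(1+\frac\ell{\sqrt R}\Big)\min\Big(\ell^{-3/2},\frac1k\Big)\lesssim k^{-1/3}.
\end{equation}

For $\ell=1,2,4,\ldots$ up to $\Lambda$, let $V_\ell$ be the sum of $|\EE\,W_m\overline{W_{m'}}|$ over the pairs $m,m'$ which lie in a common sector and have lengths in $[\ell,2\ell)$. By the triangle inequality, $(\sum_i\EE|X_i|^2)^{1/2}\le\sum_\ell V_\ell^{1/2}$.

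If $\ell\le R^{1/4}$ then these pairs have $\det(m,m')=O(1)$. Given $m$, the point $m'$ lies on one of $O(1)$ lines parallel to $m$, which leaves $O(\gcd(m_1,m_2))$ choices. So the number of pairs is $\lesssim\sum_{g\le2\ell}g(\ell/g)^2\lesssim\ell^2\log2\ell$, and by \eqref{W}
$$
V_\ell^{1/2}\lesssim\min(\ell^{-1/2},\ell/k)\sqrt{\log2\ell}.
$$

If $\ell>R^{1/4}$ then, by \eqref{W} with $N$ large, the pairs with $\big||m|-|m'|\big|>kR^{1/100}$ contribute $O(1/R)$. There are $O(\ell^2kR^{1/100}(1+\ell/\sqrt R))$ other pairs, each contributing $O(\ell^{-3})$. As $k\le R^{1/10}$, this gives $V_\ell\lesssim R^{-0.14}$.

Summing over $\ell$, and noting that $R^{-0.07}\log R\lesssim k^{-1/3}$, we find
\begin{equation}\label{Xvar}
\sum_i\EE|X_i|^2\lesssim k^{-2/3}\log k.
\end{equation}
Apply Bernstein's inequality to the real and imaginary parts of each of the seven families. By \eqref{Xsup} and \eqref{Xvar},
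\begin{equation}\label{tail}
\PP(|S'|>k^{-1/4})\lesssim\exp(-ck^{1/12}).
\end{equation}

\medskip\noindent\emph{All positions.}
Let $\mathcal B_i$ be the event that $|S'|>2k^{-1/4}$ for some $\theta\in\Gamma_i$, $x\in[0,1]^2$ and $|t|\le1$. Each term $c_mW_m$ is $O(1)$-Lipschitz in the variables $(\sqrt R\,\theta,x,t)$, which range over a box of bounded size. So $S'$ is $O(k^{24})$-Lipschitz in them. Applying \eqref{tail} on a net of mesh $k^{-25}$ we get
$$
\PP(\mathcal B_i)\lesssim k^{100}\exp(-ck^{1/12}).
$$
The event $\mathcal B_i$ depends only on the coordinates of $Y_j$ in $i+T$, where
$$
T=\bigcup_{0<|m|\le\Lambda}\Big(\Big\lfloor\frac{n\arg m}{2\pi}\Big\rfloor+\{-1,0,1,2,3\}\Big)\subseteq\ZZ/n\ZZ.
$$
It is therefore mutually independent of all but $|T|^2=O(k^{48})$ of the other events. Neither of these bounds involves $R$. If $k_0$ is large enough, the local lemma provides a $Y_j$ for which no $\mathcal B_i$ occurs. Together with the truncation estimate this proves \eqref{stage}.
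\end{proof}

This proves Theorem \ref{th:upper-plane} and completes the proof of \eqref{main}.

\begin{question}
For which $d\ge3$ is $f_d^\pm(V)\asymp V^{(d-1)/(2d)}$? In view of \cite{PS}, are the dimensions $d\equiv1\pmod4$ exceptional?
\end{question}

\end{document}
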